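# The Consistency Strength of Indestructibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** From three measurable cardinals $\kappa$, each indestructible by ${<}\kappa$-directed closed forcing, we construct a model of ZFC with a supercompact cardinal. Nothing is assumed about how the indestructibility arose. It follows that infinitely many indestructible measurable cardinals are equiconsistent with infinitely many supercompact cardinals, and likewise for a proper class. Answering a question of Apter and Hamkins, we also show that a supercompact cardinal with universal indestructibility is equiconsistent with a hypercompact cardinal.

A measurable cardinal $\kappa$ is *indestructible* if it stays measurable after all ${<}\kappa$-directed closed forcing. Laver [Lav78] produced such a cardinal from a supercompact one. Starting from a high-jump cardinal, Apter and Hamkins [AptHam99] obtained a supercompact cardinal together with *universal indestructibility*: whenever a cardinal $\gamma$ is $\lambda$-supercompact, it remains so after all ${<}\gamma$-directed closed forcing. They asked for the consistency strength of this theory, and for that of indestructible measurability. We show here that supercompactness can be recovered from indestructibility alone.

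**Main Theorem.** *If $\kappa_0<\kappa_1$ are indestructible measurable cardinals, then there is an inner model $N$ of ZF with a class forcing extension $N[G]\models\mathrm{ZFC}$ in which every indestructible measurable cardinal of $V$ above $\kappa_1$ is supercompact.*

The equiconsistencies are deduced in Corollary 12 and Theorem 13. Because the construction uses up two cardinals, it leaves open the strength of a single indestructible measurable cardinal.

The closest earlier results assume that a suitable inner model is already given. Apter and Hamkins [AptHam01] proved that a cardinal made indestructibly weakly compact by forcing with a closure point below it was supercompact in the ground model, and they conjectured an outright equiconsistency. Hamkins [Ham03] extended their theorem to extensions with the approximation and cover properties.

Without such an assumption, lower bounds have come from inner model theory. Jensen, Schimmerling, Schindler and Steel [JSSS09] obtain proper classes of strong cardinals and of Woodin cardinals from an indestructible weakly compact cardinal. As far as we know, all published unconditional bounds lie below a Woodin limit of Woodin cardinals. The equiconsistencies of Neeman and Steel [NeeSte16] at subcompact cardinals assume an iterability hypothesis. In the other direction, Apter and Sargsyan lowered the hypothesis for universal indestructibility [AptSar07] and found the exact strength of a weak version for strong cardinals [AptSar10].

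Our argument uses no fine structure. If $\delta$ is measurable after adding a Cohen subset $g\subseteq\delta$ to a model $W$, then the target $M$ of the resulting embedding contains $g$. We arrange that $M$ can recognize which of its sets lie in $W$. Thus $M$ sees something resembling a ground model with a closure point, and by elementarity so does $V$. Two applications of this idea produce $N$.

Let us fix some terminology. A *generic $\lambda$-embedding at $\kappa$* is a map $i:V\to V'$ obtained by forcing with a ${<}\kappa$-directed closed poset, taking the ultrapower of the extension $V[H]$ by a normal fine measure on $P_\kappa\lambda$, and restricting to $V$. (Fuchs [Fuc10] studies related embeddings.) The ultrapower has the form $V'[i(H)]$, and $i(H)$ adds no sequences of length less than $i(\kappa)$. So $V'$ is an inner model of $V[H]$, closed there under $\lambda$-sequences, and $\lambda<i(\kappa)$. If $\kappa$ is an indestructible measurable cardinal and $\lambda\geq\kappa$, then $\operatorname{coll}(\kappa,\lambda)$ adds such an embedding, given by a normal measure on $\kappa$.

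The first three lemmas concern the following situation. The cardinal $\delta$ is inaccessible in $W\models\mathrm{ZFC}$, and
$$U=W[g][H],$$
where $g$ is generic for $\operatorname{Add}(\delta,1)$ and $H$ is generic for a further ${\leq}\delta$-closed forcing, possibly trivial. A set is *small* if it has size at most $\delta$. In $U$, the model $W$ is closed under $\omega$-sequences, and every small subset of $W$ is covered by a small member of $W$. Put $r=P(\delta)^W$. An inner model $M\models\mathrm{ZFC}$ of $U$ is *wide* if $r\in M$ and $M$ is closed under $\delta$-sequences in $U$.

The first lemma strengthens the approximation property. Its proof is Mitchell's argument for that property, as presented in [Ham03].

**Separation Lemma 1.** *Let $A,B\in U$ be subsets of a set in $W$. Suppose that for each small $\tau\in W$, some set in $W$ includes $A\cap\tau$ and is disjoint from $B\cap\tau$. Then some set in $W$ includes $A$ and is disjoint from $B$. In particular, if $A\cap\tau\in W$ for all small $\tau\in W$, then $A\in W$.*

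**Proof:** Write the forcing as $\operatorname{Add}(\delta,1)*\dot{\mathbb Q}$, and suppose that $(p^*,\dot q^*)$ forces $\dot A,\dot B$ to be a counterexample. Given $(p,\dot q)\leq(p^*,\dot q^*)$, there is an $x$ which one extension of $(p,\dot q)$ forces into $\dot A$ and another forces into $\dot B$. Otherwise the set of all $x$ that can be forced into $\dot A$ below $(p,\dot q)$ would separate the two sets. We may take the first coordinates of these extensions to be incompatible, and then mix their second coordinates into a single name, forced outright to lie below $\dot q$.

Do this successively for the $\delta$ many $p\leq p^*$, using the closure of $\dot{\mathbb Q}$ at limits and at the end. We obtain one name $\dot q$ and, for each $p\leq p^*$, a point $x_p$ and conditions $p^0,p^1\leq p$ with
$$(p^0,\dot q)\Vdash \check x_p\in\dot A,\qquad (p^1,\dot q)\Vdash \check x_p\in\dot B.$$
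Some $(p,\dot q')\leq(p^*,\dot q)$ forces that a particular $s\in W$ separates $\dot A$ from $\dot B$ on the small set of all these points. Then $(p^0,\dot q')$ shows that $x_p\in s$, while $(p^1,\dot q')$ shows that $x_p\notin s$, a contradiction.

For the last assertion, take $B$ to be the complement of $A$. $\square$

We refer to that last assertion as *approximation*. The next lemma resembles the definability of the ground model [Lav07], but it applies to models which need not include $W$.

**Recognition Lemma 2.** *There is a single formula $\psi$ such that whenever $M$ is wide and $x\in M$, we have $M\models\psi(x,r)$ if and only if $x\in W$.*

**Proof:** Let $T$ be the transitive closure of $\{x\}$, and consider the following game of length $\omega$. In round $n$, player I plays a small $u_n\subseteq T$. Player II answers with a small extensional $a_n\subseteq T$ which includes $u_n$ and her earlier moves. She must ensure that the transitive collapse of $a_n$, and the images of her earlier moves under the collapsing map, belong to $H_{\delta^+}^W$. This last set is computed from $r$. She wins if she can always move.

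Let $\psi$ say that II has a winning strategy. The game is closed and has the same positions in $M$ as in $U$. The ordinal ranks of positions are absolute, so the two models agree on the winner.

If $x\in W$, then II wins by playing sets in $W$. Conversely, fix a winning strategy for II. We show by $\in$-induction that each $y\in T$ is in $W$. Assume $y\subseteq W$, and let $\tau\in W$ be small. Let I put $y$ into his first move. As play proceeds, he chooses increasing small extensional sets $\tau_n\in W$ with $\tau\subseteq\tau_0$ and $a_n\cap W\subseteq\tau_{n+1}$, and he plays $u_n\supseteq\tau_n\cap T$.

Put $a=\bigcup_n a_n$ and $\sigma=\bigcup_n\tau_n$. Then $\sigma\in W$ and $a\cap W=\sigma\cap T$. The transitive collapse of $a$ is in $W$, being the direct limit of an $\omega$-sequence of maps in $W$. Since $T\cap W$ is transitive, the collapsing maps $\pi_a$ and $\pi_\sigma$ agree on $a\cap W$. Therefore
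$$\pi_\sigma''(y\cap\sigma)=\pi_a(y)\in W.$$
It follows that $y\cap\sigma$, and hence $y\cap\tau$, is in $W$. By approximation, $y\in W$. $\square$

To verify that a poset of a wide model $M$ forces a statement over $M$, it is enough to consider filters generic over $U$. We always choose filters in this way.

**Lemma 3.** *Let $M$ be wide, and let $H'$ be $U$-generic for a poset which is ${\leq}\delta$-closed in $M$.*

1. *$U[H']$ is an extension of $W$ of the same form, $M$ and $M[H']$ are wide in it, and $M[H']\cap U=M$.*
2. *If $i:M\to M'$ is a generic embedding at some $\kappa>\delta$, arising in $M[H']$, then $M'$ is wide. For every $x\in W\cap M$, both $i(x)$ and $i\restriction x$ belong to $W\cap M$.*

**Proof:** The poset is ${\leq}\delta$-closed in $U$, which gives the first two claims of (1). If $x\subseteq M$ lies in $M[H']\cap U$, then some condition forces over $U$ that a name in $M$ equals $\check x$, and $M$ computes $x$ from this condition and name. The equality in (1) follows by $\in$-induction.

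In (2), the model $M'$ is closed under $\delta$-sequences and $i(r)=r$, so $M'$ is wide. By Lemma 2 and elementarity, $i$ maps $W\cap M$ into $W$. If $e\in W$ enumerates a small $\tau\subseteq x$ in length at most $\delta$, then $e\in M$ and $i\circ e=i(e)\in W$. Thus $i\restriction\tau\in W$, and approximation gives $i\restriction x\in W$. Membership in $M$ follows from (1). $\square$

Indestructibility supplies wide models. The only difficulty is to get $r$ into the target, and for this we use a form of almost disjoint coding like the one in [HolLüc14].

**Coding Lemma 4.** *If $\delta$ is an indestructible measurable cardinal, then there are a forcing extension $W$ of $V$, a $W$-generic $g\subseteq\operatorname{Add}(\delta,1)$, and a generic embedding $j:V\to M$ at $\delta$, arising in $W[g]$, such that $M$ is wide in $W[g]$.*

**Proof:** Let $\mathbb C$ consist of the triples $(\alpha,t,a)$ with $\alpha<\delta$, $t\subseteq 2^{<\alpha}$, and $a\subseteq 2^\delta$ of size less than $\delta$. Let $(\alpha',t',a')$ extend $(\alpha,t,a)$ if $\alpha'\geq\alpha$, $t'\cap2^{<\alpha}=t$, $a'\supseteq a$, and $x\restriction\beta\in t'$ whenever $x\in a$ and $\alpha\leq\beta<\alpha'$. Taking unions shows that $\mathbb C$ is ${<}\delta$-directed closed. Conditions with the same $\alpha$ and $t$ are compatible, so $\mathbb C$ is $\delta^+$-c.c.

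Let $G\times g$ be generic for $\mathbb C\times\operatorname{Add}(\delta,1)$, put $W=V[G]$, and let $T$ be the union of the second coordinates of the conditions in $G$. We claim that for $x\in2^\delta$ in $W[g]$,
$$x\in V\iff x\restriction\beta\in T\text{ for all sufficiently large }\beta<\delta.$$
The forward direction holds by density. For the converse, suppose that a condition forces $\dot x\notin V$. Below it build a descending $\omega$-sequence of conditions, with $\mathbb C$-parts $(\alpha_n,t_n,a_n)$ and with $\alpha_0$ as large as desired. Arrange that condition $n+1$ decides $\dot x\restriction\beta_n$ for some $\beta_n\in(\alpha_n,\alpha_{n+1})$, and that the decided value is not an initial segment of any member of $a_n$. The union decides $\dot x\restriction\alpha$, where $\alpha=\sup_n\alpha_n$. Extend it by one level, putting on level $\alpha$ only the restrictions of the members of $\bigcup_n a_n$. This forces $\dot x\restriction\alpha\notin T$, proving the claim.

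By indestructibility, $\delta$ carries a normal measure in $W[g]$. Let $j:V\to M$ be the resulting generic embedding. The model $M$ contains every subset of $\delta$ in $W[g]$, so it contains $T$, and by the claim it contains $(2^\delta)^V$. Hence it contains $H_{\delta^+}^V$ and $\mathbb C$.

A condition $(\alpha,t,a)$ is in $G$ exactly when $t=T\cap2^{<\alpha}$ and $x\restriction\beta\in T$ for all $x\in a$ and $\beta\in[\alpha,\delta)$, since any two conditions with this property are compatible. So $G\in M$. By the chain condition, every subset of $\delta$ in $W$ has a name in $H_{\delta^+}^V$. Therefore $P(\delta)^W\in M$. $\square$

We do not claim that $W\cap M$ is a model of ZF, because its rank initial segments need not belong to $W$. Clause (3) of the next lemma is our substitute, and it is the central step of the paper.

**Thin Set Lemma 5.** *If $\kappa_0$ is an indestructible measurable cardinal, then there is a class $Y$ of sets of ordinals, definable from a parameter in $V_{\kappa_0}$, with the following properties.*

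1. *$Y$ contains every ordinal and is closed under countable joins, formed using Gödel pairing.*
2. *If $i:V\to V'$ is a generic $\lambda$-embedding at a cardinal above $\kappa_0$, then $i''\lambda\in Y^{V'}$ and $Y^{V'}\subseteq Y$.*
3. *For every such $i$ and every ordinal $\theta$, the set $Y^{V'}\cap P(\theta)$ belongs to $V$.*

**Proof:** Apply Lemma 4 with $\delta=\kappa_0$, and put $\mu=j(\kappa_0)$. Let $Y$ be the class of sets of ordinals in $W\cap M$. It is defined in $M$ by $\psi$ from the parameter $r$, which has rank below $\mu$. Properties (1)–(3) are first-order, via the forcing relation. By the elementarity of $j$, it suffices to prove them in $M$, with $\mu$ in place of $\kappa_0$.

Property (1) holds because $W$ is closed under $\omega$-sequences, and (2) follows from Lemmas 2 and 3. For (3), let $i:M\to M'$ be a generic embedding at a cardinal above $\mu$, arising in $M[H]$.

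**Claim 5.A.** *If $\langle y_\xi\mid\xi<\delta\rangle\in W\cap M$ is a sequence of subsets of $\theta$, then $A=\{\xi\mid y_\xi\in M'\}$ belongs to $W$.*

By closure, $M'$ contains $\langle y_\xi\mid\xi\in A\rangle$. Suppose that $a\in W\cap M'$ is a subset of $\theta$ of size less than $\mu$ in $M'$. Then $\langle y_\xi\cap a\mid\xi<\delta\rangle$ is in $W$. It is also in $M'$, which is closed under $\mu$-sequences in $M[H]$. So $M'$ satisfies the following statement:

> For every $a\in P_\mu\theta$ with $\psi(a,r)$, there is a $\delta$-sequence $\vec z$ of subsets of $a$ with $\psi(\vec z,r)$ such that $z_\xi=y_\xi\cap a$ for all $\xi\in A$.

The cardinal $\mu$ is indestructibly measurable in $M'$. Force over $W[g][H]$ to obtain a generic $\theta$-embedding $k:M'\to M''$ at $\mu$, assuming as we may that $\theta\geq\mu$. By Lemma 3, $k\restriction\theta\in W\cap M'$. Apply $k$ to the displayed statement and take $a=k''\theta$. We obtain $\vec z\in W\cap M''\subseteq M'$ with $z_\xi=k''y_\xi$ for all $\xi\in A$.

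Let $y'_\xi=k^{-1}[z_\xi]$. The sequence $\langle y'_\xi\mid\xi<\delta\rangle$ lies in $W\cap M'$. If $\xi\in A$, then $y'_\xi=y_\xi$. If $\xi\notin A$, then $y'_\xi\neq y_\xi$, because $y'_\xi\in M'$. Thus $A=\{\xi\mid y'_\xi=y_\xi\}\in W$, proving the claim.

Now let $Y'=W\cap M'\cap P(\theta)$. Fix in $W$ an $\operatorname{Add}(\delta,1)$-name for $W\cap M\cap P(\theta)$. For $p\in g$, let $X_p\in W$ be the set of those $y\in P(\theta)^W$ which $p$ forces into this set. Then $X_p\subseteq M$ and $Y'\subseteq\bigcup_{p\in g}X_p$.

Any $\delta$-sequence in $W$ of members of $X_p$ belongs to $M$. So the claim and approximation give $Y'\cap X_p\in W$. There are only $\delta$ many $p$, and $H$ adds no $\delta$-sequences over $W[g]$. Hence $\langle Y'\cap X_p\mid p\in g\rangle\in W[g]$, and so $Y'\in W[g]\cap M[H]=M$. $\square$

We next describe the kind of inner model we are after. It is a choiceless relative of the models with the approximation and cover properties studied in [Ham03] and [Gol20]. Fix an inaccessible $\kappa$, and put $\nu=2^\kappa$. For transitive $N$, write $N_\alpha=N\cap V_\alpha$. A set $z$ is *locally in $N$* if for every $a$ of size less than $\kappa$ there is $y\in N$ with $z\cap a=y\cap a$.

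Let $N$ be an inner model of ZF, or a rank initial segment of one whose height is a limit ordinal above $\nu^+$. Call $N$ *$\kappa$-close* if for every ordinal $\alpha\in N$:

- **(a)** every subset of $N_\alpha$ of size less than $\kappa$ is included in a member of $N$ of size at most $\nu$;
- **(b)** every subset of $N_\alpha$ which is locally in $N$ belongs to $N$.

Sizes here are computed in the surrounding model of ZFC. A *hull* is an $X\prec H_\chi$, for a large regular $\chi$, which includes $\nu+1$ and is closed under ${<}\kappa$-sequences.

**Hull Lemma 6.** *Let $M\models\mathrm{ZFC}$ be an inner model closed under $\nu$-sequences, possibly $V$ itself, and let $N$ be $\kappa$-close in $M$.*

1. *If $X$ is a hull with $N_{\alpha+1}\in X$ and $X\cap N_\alpha\in M$, where $\alpha\in N$, then $X\cap N_\alpha\in N$.*
2. *If $N^*$ is $\kappa$-close in $V$, has the same height as $N$, and satisfies $N^*\cap H_{\nu^+}=N\cap H_{\nu^+}$, then $N=N^*\cap M$.*

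**Proof:** For (1), let $|a|<\kappa$. The set $a\cap X\cap N_\alpha$ belongs to $X$. By (a) and elementarity, it is included in some $y\in X\cap N_{\alpha+1}$ of size at most $\nu$. Then $y\subseteq X$, so $y$ agrees with $X\cap N_\alpha$ on $a$. Now apply (b).

For (2), we show by $\in$-induction that if $z\in M$ lies in one of $N,N^*$, then it lies in both. By induction, $z$ is a subset of both. Fix $\alpha\in N$ above its rank. Given $a$ of size less than $\kappa$, take a hull $X\supseteq a$ of size $\nu$ containing $z$, $N_{\alpha+1}$ and $N^*_{\alpha+1}$, and let $\pi$ be its collapsing map. By (1), $\pi\restriction(X\cap N_\alpha)\in N$ and $\pi\restriction(X\cap N^*_\alpha)\in N^*$.

Whichever model contains $z$ therefore contains $\pi(z)$. Since $\pi(z)\in H_{\nu^+}$, both models contain it, and so both contain its pointwise preimage $z\cap X$. Thus $z$ is locally in both models, and (b) applies. $\square$

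**Inner Model Theorem 7.** *Let $\kappa_0<\kappa_1$ be indestructible measurable cardinals, and let $\nu=2^{\kappa_1}$. There is an inner model $N$ of ZF, definable from $\kappa_1$ and $N\cap H_{\nu^+}$, which is $\kappa_1$-close in $V$ and in every extension by ${\leq}\nu$-closed forcing.*

**Proof:** Let $Y$ be given by Lemma 5. Apply Lemma 4 afresh, now with $\delta=\kappa_1$, to obtain $W$, $g$ and $j:V\to M$. Put $\kappa=j(\kappa_1)$. By elementarity, it suffices to prove the conclusion in $M$ for $\kappa$. The class $Y^M$ satisfies Lemma 5 in $M$. Moreover, Lemma 5(3), applied in $V$ to $j$, shows that each set $Y^M\cap P(\theta)$ lies in $V$, and hence in $W$.

Fix a limit ordinal $\theta$ above $((2^\kappa)^+)^M$. We first construct a $\kappa$-close model of height $\theta$. In $M$, let
$$\theta_0=|V_\theta|,\qquad\theta_{n+1}=\beth_\omega(\theta_n),\qquad\Theta=\sup_n\theta_n,\qquad Z=Y^M\cap P(\Theta).$$
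Then $Z\in W\cap M$. It is transitive, includes $\Theta$, and is closed under countable joins.

Let $H$ be $W[g]$-generic for the full-support product $\prod_n\operatorname{coll}(\kappa,\theta_n)$ of $M$. The $n$th factor gives a generic $\theta_n$-embedding $i_n:M\to M_n$ at $\kappa$. Counting functions on $\kappa$ shows that $i_n(\theta_m)<\theta_{m+1}$ for $m\geq n$. So $i_n(\Theta)=\Theta$, and $i_n(Z)\subseteq Z$ by Lemma 5(2). By Lemma 3 and the closure of $W$ under $\omega$-sequences, $W\cap M$ contains $i_0(Z)$ and
$$F=\{(n,\alpha,x)\mid x\in Z,\ \alpha\in i_n(x)\}.$$

**Claim 7.A.** *There is $E\subseteq i_0(Z)\times P(Z)$ in $W$ such that $i_0(B)=\{y\mid(y,B)\in E\}$ for every $B\subseteq Z$ in $W\cap M$.*

Consider the pairs $(y,B)$ with $y\in i_0(Z)$ and $B\in P(Z)\cap W\cap M$. We must separate those with $y\in i_0(B)$ from those with $y\notin i_0(B)$. By Lemma 1, it suffices to do so on a small $\tau\in W$.

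In $W$, list without repetition the members $y_\xi$ of $i_0(Z)$ that occur as first coordinates in $\tau$. In $M$, list the relevant second coordinates as $B_\eta$. Both lists have length at most $\delta$, so the set $S=\{(\xi,\eta)\mid y_\xi\in i_0(B_\eta)\}$ belongs to $M$ and is fixed by $i_0$. In $M_0$, the sequence $\vec y$ satisfies $\psi(\vec y,r)$ and realizes the pattern $S$. By elementarity there is $\vec t\in W\cap M$ such that $t_\xi\in B_\eta$ exactly when $(\xi,\eta)\in S$. Then $\{(y_\xi,B)\in\tau\mid t_\xi\in B\}$ is the required set in $W$. This proves the claim.

Working in $W$, let $K=L(Z)[F,E]$, the model of ZF constructed over $Z$ with predicates $F$ and $E$. Compare its hierarchy with the one built in $M[H]$ using, in place of $E$, the predicate $\{(y,B)\mid B\in P(Z)^M,\ y\in i_0(B)\}$. If the two hierarchies agree at some level, then that level belongs to $W\cap M[H]=W\cap M$. The two predicates then agree on it, and so the hierarchies agree at the next level. By induction they coincide, and $K\subseteq W\cap M$. Note that $K$ contains $F$ and $i_0\restriction(P(Z)\cap K)$.

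Fix $\alpha<\theta$, and write $K_\alpha=K\cap V_\alpha$. As usual for such a hierarchy, $K$ has a surjection from $\gamma\times Z^{<\omega}$ onto $K_{\alpha+1}$, for some ordinal $\gamma$. For each element of $K_{\alpha+1}$, retain only the least ordinal that occurs in a preimage of it. At most $\theta_0$ ordinals are retained, as counted in $M$, so they have order type less than $\Theta$. Since $\Theta\times Z^{<\omega}$ is coded in $Z$, there is a surjection
$$s:Z\to K_{\alpha+1}$$
in $K$. We use it to verify (a) and (b) in $M$.

**Claim 7.B.** *If $z\subseteq K_\alpha$ is in $M$ and is locally in $K$ there, then $z\in K$.*

In $M$, for each $a\in P_\kappa(K_\alpha)$ there is $v\in Z$ with $z\cap a=s(v)\cap a$. Apply $i_0$ and take $a=i_0''K_\alpha$. We obtain $w\in i_0(Z)\subseteq Z$ such that for all $x\in K_\alpha$,
$$x\in z\iff i_0(x)\in i_0(s)(w)\iff w\in i_0(\{v\in Z\mid x\in s(v)\}).$$
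The last condition can be evaluated in $K$, which proves the claim.

**Claim 7.C.** *In $M$, every subset of $K_\alpha$ of size less than $\kappa$ is included in a member of $K$ of size at most $2^\kappa$.*

Using $s$, it suffices to cover a family $\{x_\xi\mid\xi<\gamma\}\subseteq Z$ with $\gamma<\kappa$. Say that two sets of ordinals have the same *type* if there is an order isomorphism between them which preserves membership and nonmembership in each $x_\xi$. Sets of size less than $\kappa$ have at most $\kappa$ many types. So in $M$ we can choose sets $\sigma_n\subseteq\theta_n$ of size at most $\kappa$ such that every member of $Y^M\cap P_\kappa\theta_n$ has the same type as some member of $Y^M\cap P(\sigma_n)$.

By Lemma 5(2), $i_n''\theta_n\in Y^{M_n}$. By elementarity, it has the same type, relative to the sets $i_n(x_\xi)$, as some $a_n\subseteq i_n(\sigma_n)$ in $Y^{M_n}$. Again by Lemma 5(2), $a_n\in Z$. The sequence $\langle a_n\mid n<\omega\rangle$ is in $M$, so its join is in $Z$, and the sequence is in $K$. Let $e_n:\theta_n\to a_n$ be the increasing enumeration, and define in $K$
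$$D=\{x\in Z\mid \forall n<\omega\ \forall\beta<\theta_n\ (\beta\in x\leftrightarrow e_n(\beta)\in i_n(x))\}.$$
By the choice of the $a_n$, each $x_\xi$ belongs to $D$. If $x,x'\in D$ agree on $\bigcup_n\sigma_n$, then $i_n(x)$ and $i_n(x')$ agree on $a_n$ for every $n$, and so $x=x'$. Thus $|D|\leq2^\kappa$ in $M$, proving the claim.

We have shown that for arbitrarily large $\theta$ there is a set in $W\cap M$ of height $\theta$ which is $\kappa$-close in $M$. There are only set many possibilities for its intersection with $H^M_{(2^\kappa)^+}$, so one value $b$ occurs for unboundedly many $\theta$. In $M$, let $N$ be the union of all $\kappa$-close sets having this intersection $b$. By Lemma 6(2), these sets are rank initial segments of one another.

Consequently $N\subseteq W$. Also $N$ is transitive, is closed under the Gödel operations, and contains each $N_\alpha$. So it is an inner model of ZF [Jec03, Theorem 13.9], and it is $\kappa$-close in $M$.

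Finally, let $H'$ be $W[g]$-generic for a ${\leq}2^\kappa$-closed poset of $M$. Property (a) clearly persists in $M[H']$. Suppose that $z\subseteq N_\alpha$ is locally in $N$ there. For small $\tau\in W$ we have $\tau\cap N_\alpha\in M$, so $z\cap\tau=y\cap\tau$ for some $y\in N_{\alpha+1}\subseteq W$. By approximation, $z\in W\cap M[H']\subseteq M$. Hence $z\in N$. $\square$

From now on, $N$ and $\nu$ are as in Theorem 7, and hulls are taken with respect to $\kappa_1$. The next lemma is the analogue for $N$ of the main theorem of [Ham03].

**Lemma 8.** *Let $i:V\to V'$ be a generic $|V_\beta|$-embedding at $\kappa$, where $\kappa_1<\kappa<\beta$, and let $N'=i(N)$. Then $N'=N\cap V'$. In particular, $N'_\beta=N_\beta$, every $N'_\alpha$ is in $N$, and every function in $N$ from a subset of $N_\beta$ into $N'$ belongs to $N'$. Moreover, $i\restriction N_\beta\in N'$.*

**Proof:** Work in the extension $V[H]$ where $i$ arises. There $N$ is $\kappa_1$-close, and $N'$ is $\kappa_1$-close in $V'$. The two have the same intersection with $H_{\nu^+}$, since $\nu^+<\kappa$. Lemma 6(2) gives $N'=N\cap V'$. The next three assertions follow from this and the closure of $V'$.

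Any subset of $N_\beta$ of size less than $\kappa_1$ is included in an extensional $x\subseteq N_\beta$ in $N$ of size $\nu$, by Lemma 6(1). Then $i''x=i(x)\in N$. The map $i\restriction x$ is the unique isomorphism from $x$ to $i(x)$, so it is in $N$. Thus $i\restriction N_\beta$ is locally in $N$. It therefore belongs to $N$, and hence to $N'$. $\square$

It remains to force the Axiom of Choice over $N$. We adapt Woodin's iterated collapse [Woo10, Theorem 226], using a variant of Usuba's Löwenheim–Skolem cardinals [Usu21]. In a model of ZF, say that $\lambda>\gamma$ is *ample over $\gamma$* if for every $\alpha>\lambda$ and $x\in V_\alpha$ there is $X\prec V_\alpha$ such that:

- $V_\lambda\cup\{x\}\subseteq X$;
- $X$ is a surjective image of $V_\lambda$;
- $X$ contains every function from $V_\gamma$ to $X$ that lies in $V_\alpha$.

**Lemma 9.** *Let $\gamma>\nu$ and $\rho=|V_\gamma|$. Every beth fixed point $\lambda$ of $V$ with cofinality $\rho^+$ is ample over $\gamma$ in $N$.*

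**Proof:** Given $\alpha>\lambda$ and $x\in N_\alpha$, take a hull $X_0$ of size $2^\rho$ which is closed under $\rho$-sequences, includes $\rho^+$, and contains $x$, $\lambda$ and $N_{\alpha+2}$. Then $X_0\cap\lambda$ is cofinal in $\lambda$. Let
$$X_1=\{f(v)\mid f\in X_0\text{ is a function on }V_\lambda,\ v\in V_\lambda\}.$$
This is an elementary substructure of $H_\chi$ including $X_0\cup V_\lambda$. It is closed under $\rho$-sequences, because both $X_0$ and $V_\lambda$ are. By Lemma 6(1), $X=X_1\cap N_\alpha$ belongs to $N$. It has all the required properties, provided that $N$ has a surjection from $N_\lambda$ onto it.

Let $S$ consist of the extensional members of $X_0\cap N_{\alpha+1}$ whose transitive collapse lies in $V_\lambda$, that is, those of size less than $\lambda$. By Lemma 6(1), $S\in N$. Each member of $S$ is included in $X$. Conversely, let $f(v)\in X$, and choose $\beta\in X_0\cap\lambda$ with $v\in V_\beta$. By Lemma 6(1), the set $f''V_\beta\cap N_\alpha$ is included in an extensional member of $N_{\alpha+1}$ of size less than $\lambda$, and by elementarity there is such a set in $X_0$. Thus $X=\bigcup S$.

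In $N$, the collapsing map of $X_0\cap N_{\alpha+1}$ injects $S$ into $N_\lambda$. The collapsing maps of the members of $S$ inject each of them into $N_\lambda$, uniformly. Inverting these maps gives the surjection. $\square$

Working in $N$, define an iteration $\langle\mathbb P_\xi\mid\xi\in\mathrm{Ord}\rangle$ with direct limit $\mathbb P$. At stage $\xi$:

- $\mu_\xi$ is the least infinite regular cardinal of $N[G_\xi]$ above all earlier $\mu_\zeta$;
- $\gamma_\xi$ is the least limit ordinal $\gamma>\nu$ such that $\mathbb P_\xi\in N_\gamma$ and $\mathbb P_\xi$ forces $\mu_\xi<\gamma$;
- $\lambda_\xi$ is the least ordinal ample over $\gamma_\xi$ in $N$;
- we force with $\operatorname{coll}(\mu_\xi,N_{\lambda_\xi})$, the poset in $N[G_\xi]$ of sequences from $N_{\lambda_\xi}$ of length less than $\mu_\xi$.

For conditions at stage $\xi$, we use names consisting of pairs $(\check u,p)$ with $u\in\gamma_\xi\times N_{\lambda_\xi}$ and $p\in\mathbb P_\xi$. At a limit $\xi$, we take the direct limit if all earlier $\mathbb P_\zeta$ lie in $N_\xi$ and no $N_\gamma$ with $\gamma<\xi$ maps cofinally into $\xi$ in $N$. Otherwise we take the inverse limit.

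**Lemma 10.** *For every $\xi$, the cardinal $\mu_\xi$ exists and $N[G_\xi]$ satisfies $\mathrm{DC}_{<\mu_\xi}$. In that model, each tail $\mathbb P_\eta/G_\xi$ has lower bounds for directed families indexed by ordinals below $\mu_\xi$. The whole iteration forces ZFC. For every $\alpha$ there is $\theta$ such that $\mathbb P_\theta$ forces $V_\alpha$ to be well-orderable and of size less than $\mu_\theta$.*

**Proof:** We prove the first two assertions by simultaneous induction on the length of the iteration. Given a name for a directed family in a tail, take the condition whose $\zeta$th coordinate is the canonical name for the union of the $\zeta$th coordinates of the family. This requires no choice. Each union is a condition, since $\mu_\zeta\geq\mu_\xi$ is regular. At a direct limit stage $\zeta>\xi$, the possible supports are indexed in $N$ by a subset of $\mathbb P_\xi\times\gamma_\xi$, so their union is bounded in $\zeta$. This gives the closure of the tails.

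Under $\mathrm{DC}_{<\mu}$, a ${<}\mu$-closed forcing adds no ${<}\mu$-sequences of ground model sets and preserves $\mathrm{DC}_{<\mu}$. Both facts follow by using dependent choice to build a descending sequence of conditions, together with values or names. So at a limit stage $\xi$, the ordinal $\mu=\sup_{\zeta<\xi}\mu_\zeta$ is a cardinal and $\mathrm{DC}_{<\mu}$ holds. If $\mu$ is regular, then $\mu_\xi=\mu$. If $\mu$ is singular, then $\mathrm{DC}_\mu$ holds by [Jec73, Theorem 8.1], so $\mu^+$ is regular and $\mu_\xi=\mu^+$.

For the successor step, write $\mu,\gamma,\lambda$ for $\mu_\xi,\gamma_\xi,\lambda_\xi$. It suffices to prove $\mathrm{DC}_\mu$ in $N[G_{\xi+1}]$, since then $\mu^+$ is regular there. Fix a name for an instance of $\mathrm{DC}_\mu$. Take $\alpha$ large, with $N_\alpha$ sufficiently elementary in $N$ and $\operatorname{cf}^V(\alpha)>|V_\gamma|$. Let $X\prec N_\alpha$ witness ampleness and contain both this name and $\mathbb P_{\xi+1}$. Since $\mathbb P_\xi\subseteq X$, the Tarski–Vaught test gives $X[G_\xi]\prec N_\alpha[G_\xi]$.

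Suppose that $h:\beta\to X$ is in $N[G_\xi]$, where $\beta<\mu$. The function sending $(p,\iota)$ to the value in $X$ that $p$ forces for $\dot h(\iota)$, when there is one, maps a subset of $N_\gamma$ into $X$. It belongs to $N_\alpha$ by the choice of cofinality, and hence to $X$. So $h\in X[G_\xi]$.

In particular, $X[G_\xi]$ includes the stage $\xi$ poset, and so $X[G_{\xi+1}]\prec N_\alpha[G_{\xi+1}]$. Given a ${<}\mu$-sequence from $X[G_{\xi+1}]$ in $N[G_{\xi+1}]$, use $\mathrm{DC}_{<\mu}$ to choose names in $X$ for its terms. The sequence of names lies in $N[G_\xi]$, and hence in $X[G_\xi]$. Thus $X[G_{\xi+1}]$ is closed under ${<}\mu$-sequences. It is also well-orderable, because $N_\lambda$ now is. We solve the given instance of $\mathrm{DC}_\mu$ by always choosing the least suitable element of $X[G_{\xi+1}]$.

Every set of $N$ is eventually well-orderable and of size less than $\mu_\xi$. The rest of the iteration is then ${<}\mu_\xi$-closed, and $\mathrm{DC}_{<\mu_\xi}$ extends to definable classes by reflection. So we can meet any definable family of dense classes indexed by that set. It follows that $\mathbb P$ is pretame, so its forcing relations are definable and it preserves the axioms of ZF other than Power Set [Fri00, Chapter 2].

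The last assertion is proved by induction on $\alpha$. Once $V_\alpha$ has size less than $\mu_\theta$, the tail does not change $V_{\alpha+1}$, and a later stage collapses a set of names for its elements. At limits, pass beyond all earlier stages and collapse again. This also gives Power Set and Choice in $N[G]$. $\square$

We can now prove the Main Theorem.

**Supercompactness Theorem 11.** *Every indestructible measurable cardinal $\kappa>\kappa_1$ of $V$ is supercompact in $N[G]$.*

**Proof:** By Lemma 9 and the inaccessibility of $\kappa$ in $V$, each $\mathbb P_\xi$ with $\xi<\kappa$ lies in $N_\kappa$. So $\mathbb P_\kappa$ is a direct limit.

Fix $\lambda\geq\kappa$, and choose $\theta>\kappa$ such that $\mathbb P_\theta$ forces $|V_{\lambda+\omega}|<\mu_\theta$. Choose a limit $\beta$ far above $\lambda_\theta$. In particular, $N_\beta$ should contain $\mathbb P_\theta$-names for all sets of rank below $\lambda+\omega$, and a counterexample for every failure of ampleness between ordinals below $\lambda_\theta$. Let $i:V\to V'$ be any generic $|V_\beta|$-embedding at $\kappa$, arising in $V[H]$, and put $N'=i(N)$.

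The models $N$ and $N'$ agree about ampleness below $\lambda_\theta$. Failures transfer to $N'$ because $N'_\beta=N_\beta$. Suppose instead that $\lambda'<\lambda_\theta$ is ample over $\gamma$ in $N$, and let $x\in N'_\alpha$ with $\alpha>\lambda'$. Since $N'_\alpha\in N$, we may take a witness $X\prec N_{\alpha+\omega}$ containing $x$ and $N'_\alpha$. Then $X\cap N'_\alpha$ is elementary in $N'_\alpha$, includes $N'_{\lambda'}$, and has the required closure. In $N$ it is a surjective image of $N_{\lambda'}$, and by Lemma 8 the surjection belongs to $N'$. So $\lambda'$ is ample over $\gamma$ in $N'$.

Everything else in the definition of $\mathbb P_\theta$ is computed within $N_\beta$. Therefore $i(\mathbb P)$ begins with $\mathbb P_\theta$.

We may take $G_\theta$ to be generic over $V[H]$. Force to extend it to a generic $G'\subseteq i(\mathbb P_\kappa)$. Since $\mathbb P_\kappa$ is a direct limit, $i''G_\kappa\subseteq G'$. By Lemma 8, $i''G_\theta\in N'[G']$. It is a directed subset of $i(\mathbb P_\theta)/G'$, and it is well-orderable there with size less than $i(\kappa)\leq\mu_{i(\kappa)}^{N'[G']}$. By Lemma 10, applied in $N'$, it has a lower bound. Force below this master condition to obtain $G''\subseteq i(\mathbb P_\theta)$, and lift the embedding to
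$$i:N[G_\theta]\to N'[G''].$$

Let $\mathcal U$ consist of those $A\subseteq P_\kappa\lambda$ in $N[G_\theta]$ with $i''\lambda\in i(A)$. This is a $\kappa$-complete normal fine ultrafilter with respect to $N[G_\theta]$. The model $N'[G'']$ computes it from $i\restriction N_\beta$ and the generic filters. By the choice of $\theta$ and Lemma 10, the four models
$$N'[G''],\qquad N'[G_\theta],\qquad N[G_\theta],\qquad N[G]$$
have the same $V_{\lambda+\omega}$. So $\mathcal U\in N[G]$, where it witnesses that $\kappa$ is $\lambda$-supercompact. $\square$

**Corollary 12.** *Over ZFC:*

1. *The consistency of $n+2$ indestructible measurable cardinals implies the consistency of $n$ supercompact cardinals.*
2. *The existence of infinitely many indestructible measurable cardinals is equiconsistent with the existence of infinitely many supercompact cardinals.*
3. *The existence of a proper class of indestructible measurable cardinals is equiconsistent with the existence of a proper class of supercompact cardinals.*

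**Proof:** The lower bounds follow from Theorem 11. For the upper bounds, Apter [Apt98] showed that all supercompact cardinals can be made indestructible simultaneously. $\square$

Under universal indestructibility every measurable cardinal is indestructible, so the loss of two of them is harmless. The version of universal indestructibility for a strong cardinal in [AptHam99], for example, implies the consistency of a proper class of supercompact cardinals, since a strong cardinal is an inaccessible limit of measurable cardinals. For a supercompact cardinal we can determine the strength exactly.

A cardinal $\kappa$ is *$\alpha$-hypercompact* if it is supercompact and, for each $\beta<\alpha$, there are arbitrarily large $\lambda$ and ultrapowers $j:V\to M$ by normal fine measures on $P_\kappa\lambda$ such that $\kappa$ is $\beta$-hypercompact in $M$. It is *hypercompact* if this holds for all $\alpha$. The notion comes from [Apt12]. Perlmutter [Per15] discusses its correct formulation and shows that it is weaker in consistency strength than a Vopěnka cardinal.

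One may instead evaluate the requirement on $M$ in $V^M_{j(\kappa)}$. Read in this way, the recursion involves only set models and defines a $\Pi_2$ property. The two readings agree because $j(\kappa)$ is $\Sigma_2$-correct in $M$.

**Equiconsistency Theorem 13.** *The existence of a supercompact cardinal together with universal indestructibility is equiconsistent with the existence of a hypercompact cardinal.*

**Proof:** Assume first that there is a supercompact cardinal and universal indestructibility holds. Form $N$ and $\mathbb P$ from the first two measurable cardinals $\kappa_0<\kappa_1$. We prove by induction on $\alpha$ that every $\beth_{\kappa+\omega\cdot\alpha}$-supercompact cardinal $\kappa>\kappa_1$ is forced to be $\alpha$-hypercompact in $N[G]$. The supercompact cardinal of $V$ will then be hypercompact in $N[G]$.

Such a $\kappa$ is supercompact in $N[G]$ by Theorem 11. Fix $\alpha'<\alpha$ and $\lambda>\max(\kappa,\alpha')$. Put
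$$\rho=\beth_{\kappa+\omega\cdot\alpha'},\qquad\eta=(2^{2^\rho})^+,$$
and choose $\theta$ and $\beta>\eta$ for $\lambda$ as in the proof of Theorem 11. By universal indestructibility, $\kappa$ remains $\eta$-supercompact after $\operatorname{coll}(\eta,|V_\beta|)$. This forcing therefore adds a generic $|V_\beta|$-embedding $i:V\to V'$ at $\kappa$.

The collapse adds no subsets of $P_\kappa\rho$, and $V'$ contains the measures of $V$ on that set. So $\kappa$ is $\beth_{\kappa+\omega\cdot\alpha'}$-supercompact in $V'$. By elementarity, $V'$ satisfies the induction hypothesis at all ordinals below $i(\alpha)$. Hence $i(\mathbb P)$ forces over $N'$ that $\kappa$ is $\alpha'$-hypercompact.

Lift $i$ and derive $\mathcal U\in N[G]$ as in Theorem 11, and let $R=V_\kappa^{N[G]}$. Being $\Pi_2$, the $\alpha'$-hypercompactness of $\kappa$ holds in $i(R)$, which is an inaccessible rank initial segment of the full extension of $N'$. The factor map
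$$[f]_{\mathcal U}\mapsto i(f)(i''\lambda)$$
embeds $j_{\mathcal U}(R)$ elementarily into $i(R)$ and fixes all ordinals up to $\lambda$. So $\kappa$ is $\alpha'$-hypercompact in $j_{\mathcal U}(R)$. This completes the induction.

The converse applies the method of Apter and Sargsyan [AptSar10], who indicated its use for supercompactness, to the trial by fire of [AptHam99]. We recall that reverse Easton iteration, omitting the bound on the ranks of its posets. At stage $\gamma$, let $\delta$ be the next measurable cardinal of $V[G_\gamma]$, or $\mathrm{Ord}$ if there is none. The construction stops if some condition forces $\gamma$ to be indestructibly ${<}\delta$-supercompact. Apter and Hamkins show that in this case, below that condition, $V_\delta[G_\gamma]$ has a supercompact cardinal and satisfies universal indestructibility.

Otherwise, let $\eta_\gamma\in[\gamma,\delta)$ be least such that $\gamma$ fails to be $\eta_\gamma$-supercompact after some ${<}\gamma$-directed closed forcing. One forces with such a poset $\mathbb Q$, of least rank among those leaving no measurable cardinals in $(\eta_\gamma,|\mathbb Q|]$.

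We show by induction on $\alpha$, for all iterations of this form, that if $\gamma$ is $\alpha$-hypercompact and the construction has not stopped at or before $\gamma$, then $\eta_\gamma\geq\gamma+\alpha$ is forced. The case $\alpha=0$ is trivial. Let $\alpha'<\alpha$. Take an ultrapower $j:V\to M$ in which $\gamma$ is $\alpha'$-hypercompact, with closure far beyond $\eta_\gamma$ and the rank of the stage $\gamma$ forcing. Since $\gamma$ is $\Sigma_2$-correct, all earlier stages lie in $V_\gamma$. So the image iteration agrees with the original one below $\gamma$, and by elementarity it does not stop before $j(\gamma)$.

Let $\eta'$ and $\mathbb Q'$ be the choices of the image iteration at stage $\gamma$. The model $M[G_\gamma]$ sees the poset used in $V[G_\gamma]$, so $\eta'\leq\eta_\gamma$. Suppose that equality holds. Then the rank of $\mathbb Q'$ is at most the rank of that poset, and $\mathbb Q'$ destroys the $\eta_\gamma$-supercompactness of $\gamma$ over $V[G_\gamma]$ as well. Now the lifting argument of [AptHam99] applies. Lift $j$ through the iteration and through $\mathbb Q'$, by forcing with the tail and then below a master condition. This further forcing is closed up to a measurable cardinal of the target above $\eta_\gamma$, so it cannot have added the derived measure on $P_\gamma\eta_\gamma$. That contradicts the choice of $\mathbb Q'$.

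Thus $\eta'<\eta_\gamma$. The induction hypothesis in $M$ gives $\gamma+\alpha'\leq\eta'<\eta_\gamma$, as required. For a hypercompact $\gamma$ no ordinal $\eta_\gamma$ can satisfy all these inequalities, so the construction stops at or before $\gamma$. $\square$

Some parts of the questions in [AptHam99] remain. Our proof spends one indestructible cardinal to obtain the class $Y$, and a second to build the model $N$ around it.

**Question 14.** *Is a single indestructible measurable cardinal equiconsistent with a supercompact cardinal?*

The Recognition Lemma needs a target closed under $\delta$-sequences, which weak compactness does not provide. So the conjecture of [AptHam01] is not settled here, even in the following weaker form.

**Question 15.** *Does a proper class of indestructible weakly compact cardinals, or of indestructible Ramsey cardinals, imply the consistency of a supercompact cardinal?*
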